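# Non-Noetherian permutation modules and the isomorphism problem for oligomorphic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an oligomorphic permutation group whose permutation module fails the ascending chain condition over every field. This answers a 1991 question of Camina and Evans and disproves a conjecture of Bojańczyk, Fijalkow, Klin and Moerman. The failure persists for an ω-categorical Ramsey structure. The group comes from Snowden's correspondence between finitely-powered regular categories and oligomorphic groups. We also show that topological isomorphism of oligomorphic groups is Borel bireducible with the universal countable Borel equivalence relation.

## 1. Introduction

A permutation group $G$ on a countably infinite set $W$ is *oligomorphic* if it has finitely many orbits on each $W^n$. The closed oligomorphic groups are the automorphism groups of ω-categorical structures.

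### 1.1 The Camina–Evans question

For a commutative ring $R$, let $RW$ be the permutation module with basis $W$. Camina and Evans [CE, Question 2] asked:

> If $G$ is oligomorphic on $W$ and $F$ is a field, does $FW$ satisfy the ascending chain condition on submodules?

Bojańczyk, Fijalkow, Klin and Moerman [BFKM] independently conjectured a positive answer, which would mean that equivariant subspaces of orbit-finitely spanned vector spaces are again orbit-finitely spanned. The question is stated as open in the 2026 papers [E, Question 1.1] and [YBK].

The previously known results, surveyed in those two papers, are as follows.

- The answer is positive when $W$ has a nice enumeration in the sense of Ahlbrandt and Ziegler [CE]. Ivanov showed that such enumerations need not exist; see [E].
- The module has finite length for sets interpretable in a pure set or in $(\mathbb Q,<)$; see [BFKM].
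- Yang, Bojańczyk and Klin [YBK] proved finite length for free amalgamation classes in finite binary languages and their generically ordered expansions. In characteristic zero they proved it for structures with suitable finite approximations.
- The *descending* chain condition can fail, for example for an infinite-dimensional $\mathbb F_2$-vector space with $F=\mathbb F_2$.
- Evans [E] developed a duality theory aimed at the question for ω-categorical Ramsey structures, that is, for extremely amenable $G$.

We show that the answer is negative, even in Evans's setting.

**Theorem A.** *There are a closed, transitive, oligomorphic group $G\le \operatorname{Sym}(W)$ and vectors $v_2,v_3,\ldots\in\mathbb ZW$ with the following properties.*

1. *For every nonzero commutative ring $R$, no $v_n$ lies in the $RG$-submodule of $RW$ generated by the others.*
2. *$G$ has a closed, oligomorphic, extremely amenable subgroup.*

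By (1), the map $I\mapsto\sum_{n\in I}RGv_n$ embeds the poset of subsets of $\{2,3,\dots\}$ in the poset of submodules. So both chain conditions fail over every field. The same submodules are invariant under the subgroup in (2), so both conditions also fail for an ω-categorical Ramsey structure.

### 1.2 The isomorphism problem

Two closed oligomorphic groups are topologically isomorphic exactly when the corresponding structures are bi-interpretable. Kechris, Nies and Tent [KNT] asked for the Borel complexity of this relation.

Nies, Schlicht and Tent [NST] proved that it is Borel reducible to the universal countable Borel equivalence relation $E_\infty$. They left open whether it is *smooth*, that is, reducible to equality on $\mathbb R$. Paolini [P] and Nies–Paolini [NP] proved smoothness for several subclasses.

Nies and Paolini also asked whether the group $\operatorname{Out}(G)$ of continuous outer automorphisms is always profinite. They suggested that a non-smoothness proof would need groups that are not *G-finite*. (A group is G-finite if every open subgroup has a least open subgroup of finite index.) The smoothness and profiniteness questions are Problems 19 and 21 of [B].

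**Theorem B.** *To each connected locally finite graph $\Gamma$ with at least two vertices one can assign a G-finite closed oligomorphic group $G_\Gamma$ such that:*

1. *$G_\Gamma$ and $G_{\Gamma'}$ are topologically isomorphic if and only if $\Gamma\cong\Gamma'$;*
2. *$\operatorname{Out}(G_\Gamma)\cong\operatorname{Aut}(\Gamma)$ as abstract groups;*
3. *on graphs with vertex set $\mathbb N$, the assignment is Borel.*

*Consequently, topological isomorphism of closed oligomorphic groups is Borel bireducible with $E_\infty$, and $\operatorname{Out}(G)$ need not be profinite.*

### 1.3 Method

Snowden [S] showed that a regular category in which every object has finitely many subobjects gives rise to a pro-oligomorphic group. He used this to compare two constructions of tensor categories.

For Theorem A we apply his construction to simplicial complexes with marked minimal non-faces. A minimal non-face becomes a face when two of its vertices are identified. Large minimal non-faces are therefore invisible in small quotients, much as high-arity relations are invisible on small sets in classical ω-categorical constructions. Inclusion–exclusion nevertheless detects minimal non-faces of every size inside a single permutation module.

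Snowden also showed that the objects of an exact category of this kind can be recovered from the group as its simply connected transitive sets [S, Theorem 1.1(b)]. The proof of Theorem B has a similar step. The category used there is not regular, so we prove the required analogue directly.

Our examples do not address the finite length question for structures homogeneous in a finite relational language [E, Question 1.2].

## 2. Marked complexes and their group

A *marked complex* $X$ consists of a finite vertex set $V_X$ and two families $\Delta_X\subseteq\Lambda_X$ of nonempty subsets of $V_X$. Members of $\Delta_X$ are *faces* and members of $\Lambda_X$ are *cells*. We require that every singleton is a face, and that every nonempty proper subset of a cell is a face. A cell that is not a face is a *hole*.

A *morphism* $f:X\to Y$ is a map of vertex sets sending faces to faces and cells to cells. It is a *cover* if $f(\Delta_X)=\Delta_Y$ and $f(\Lambda_X)=\Lambda_Y$. Call this category $\mathcal E$. We use two observations throughout.

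**(L1)** If a morphism is not injective on a cell $T$, then the image of $T$ is a face. Indeed, it is also the image of a proper subset of $T$.

**(L2)** If $f:X\to Y$ is a cover, then each cell $S$ of $Y$ is the bijective image of a cell of $X$, which can be chosen to be a face if $S$ is a face. Indeed, take a cell (or face) mapping onto $S$ and keep one vertex over each vertex of $S$.

A category is *regular* if it has finite limits, kernel pairs have coequalizers, and regular epimorphisms are stable under base change. It is *finitely-powered* if every object has finitely many subobjects.

**Proposition 2.1.** *$\mathcal E$ is a finitely-powered regular category, and its regular epimorphisms are the covers.*

*Proof.* **Limits.** The one-point complex is final. Given $f:X\to Z$ and $g:Y\to Z$, make $V_X\times_{V_Z}V_Y$ a marked complex as follows. A nonempty subset is a face if both its projections are faces. It is a cell if both its projections are cells and all its nonempty proper subsets are faces.

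Compatible morphisms $C\to X$ and $C\to Y$ induce a vertex map $u$ into this complex, and $u$ sends faces to faces. If $T$ is a cell of $C$, both projections of $u(T)$ are cells. Every nonempty proper subset of $u(T)$ is the image of a proper subset of $T$, hence is a face. So $u$ is a morphism, and we have constructed the fibre product.

**Coequalizers.** For any map $f$ from $V_X$ to a set, put
$$\operatorname{im}f=(f(V_X),f(\Delta_X),f(\Lambda_X)).$$
This is a marked complex, again because proper subsets of $f(T)$ are images of proper subsets of $T$. A morphism out of $X$ that is constant on the fibres of $f$ factors uniquely through $X\to\operatorname{im}f$. So when $f$ is a morphism, $X\to \operatorname{im}f$ is the coequalizer of its kernel pair. In particular, the regular epimorphisms are exactly the covers.

**Base change.** Let $f:X\to Z$ be a cover, $g:Y\to Z$ a morphism, and $S$ a cell of $Y$. By (L2), choose a cell $T$ of $X$ mapping bijectively onto $g(S)$, with $T$ a face if $g(S)$ is one. Put
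$$S'=\{(x,y)\in T\times S: f(x)=g(y)\}.$$
This set projects bijectively onto $S$ and surjectively onto $T$.

Take a nonempty proper subset of $S'$, with projections $T_0$ and $S_0$. Then $S_0\subsetneq S$ is a face. If $T_0\ne T$, then $T_0$ is a face. If $T_0=T$, then $g(S)=g(S_0)$ is a face, so $T$ is a face by our choice. Thus $S'$ is a cell. If $S$ is a face, then so are $g(S)$, $T$ and $S'$. Hence $X\times_ZY\to Y$ is a cover.

**Subobjects.** Testing against the one-point complex shows that monomorphisms are injective on vertices. A finite set carries only finitely many marked complexes, so $\mathcal E$ is finitely-powered. ∎

We use the following form of Snowden's construction.

**Theorem 2.2** ([S, §§3.3, 4.2]). *Consider a finitely-powered regular category with countably many isomorphism classes. Call an object principal if its map to the final object is a regular epimorphism. There is an inverse sequence $X_0\leftarrow X_1\leftarrow\cdots$ of principal objects and regular epimorphisms with the following property. For every principal $X$, the set $\mathfrak B(X)$ of regular epimorphisms from this pro-object to $X$ is nonempty, and the automorphism group of the pro-object acts transitively on it.*

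This is a projective Fraïssé limit (compare [IS]), with amalgamation supplied by fibre products.

In $\mathcal E$, principal means nonempty. Let $\Omega=\varprojlim V_{X_i}$, a profinite space. We regard an element of $\mathfrak B(X)$ as a map $\Omega\to V_{X_i}\to V_X$ whose second arrow is a cover, and we call it a *cover* $\Omega\to X$.

Every continuous map $f$ from $\Omega$ to a finite set factors through some $V_{X_i}$. It is therefore a cover onto a unique marked complex $\operatorname{im}f$ with vertex set $f(\Omega)$. This complex does not depend on $i$, because the transition maps are covers.

Let $\mathfrak G$ be the group of homeomorphisms $g$ of $\Omega$ such that $\operatorname{im}(fg)=\operatorname{im}f$ for all such $f$. It contains the automorphisms of the pro-object, so it is transitive on each $\mathfrak B(X)$. Let $\mathbb B$ be the countable Boolean algebra of clopen subsets of $\Omega$.

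**Corollary 2.3.** *$\mathfrak G$ is a closed oligomorphic subgroup of $\operatorname{Sym}(\mathbb B)$.*

*Proof.* An $n$-tuple of clopen sets is the same as a continuous map $f:\Omega\to\{0,1\}^n$. By Stone duality, $\mathfrak G$ is the group of Boolean automorphisms preserving the invariant $\operatorname{im}f$ of every tuple. So it is closed. By Theorem 2.2, this invariant determines the orbit of the tuple. There are finitely many marked complexes on subsets of $\{0,1\}^n$. ∎

## 3. Proof of Theorem A(1)

Call a nonempty finite set $T\subseteq\Omega$ a *face* if $f(T)$ is a face of $X$ for every cover $f:\Omega\to X$. Let $Z_n$ be the set of $n$-element non-faces all of whose nonempty proper subsets are faces. Each $Z_n$ is $\mathfrak G$-invariant.

**Lemma 3.1.** *If $f:\Omega\to X$ is a cover and $S$ is a hole of $X$ with $n$ vertices, then $f(T)=S$ for some $T\in Z_n$.*

*Proof.* Factor $f$ through a cover $X_i\to X$. By (L2), lift $S$ successively to cells $T_j$ of $X_j$, for $j\ge i$, each mapping bijectively onto the preceding one. Then $T=\varprojlim T_j$ is an $n$-element subset of $\Omega$ with $f(T)=S$. In particular, $T$ is not a face.

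A nonempty proper subset of $T$ projects to a proper subset of $T_j$, hence to a face of $X_j$, for every $j\ge i$. Every cover out of $\Omega$ factors through such an $X_j$. So this subset is a face. ∎

Write $[n]=\{1,\dots,n\}$. Let $D_n$ be the marked complex on $[n]$ in which all nonempty subsets are faces. For $n\ge2$, let $K_n$ be the marked complex on $[n]$ in which all nonempty proper subsets are faces and $[n]$ is a hole.

Let $W\subseteq\mathbb B$ consist of the clopen sets whose indicator function is a cover onto the copy of $D_2$ on $\{0,1\}$. This is a single $\mathfrak G$-orbit. Let $G$ be the closure of the image of $\mathfrak G$ in $\operatorname{Sym}(W)$. It is transitive and oligomorphic. Since vectors have finite support, $G$ and $\mathfrak G$ have the same invariant submodules in $RW$.

For $n\geq2$, let $Y_n$ be the disjoint union of $K_n$ and a copy of $D_2$ with vertices $a,b$. Choose a cover $f_n:\Omega\to Y_n$, and put
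$$U_{n,I}=f_n^{-1}(I\cup\{a\})\qquad(I\subseteq[n]).$$
The face $\{a,b\}$ meets both $I\cup\{a\}$ and its complement, so $U_{n,I}\in W$. These $2^n$ sets are distinct, so $W$ is infinite. Define
$$v_n=\sum_{I\subseteq[n]}(-1)^{n-|I|}\,[U_{n,I}]\in\mathbb ZW .$$

For finite $T\subseteq\Omega$, define an $R$-linear functional $\varphi_T:RW\to R$ by setting $\varphi_T([U])=1$ if $T\subseteq U$, and $0$ otherwise.

If $b\in f_n(T)$, then $\varphi_T$ vanishes on every term of $v_n$. Otherwise $\varphi_T(v_n)$ is the sum of $(-1)^{n-|I|}$ over all $I$ with $f_n(T)\cap[n]\subseteq I\subseteq[n]$. Therefore
$$
\varphi_T(v_n)=\begin{cases}1&\text{if }[n]\subseteq f_n(T)\text{ and }b\notin f_n(T),\\0&\text{otherwise.}\end{cases}\tag{1}
$$

**Lemma 3.2.** *If $T\in Z_m$ and $m\ne n$, then $\varphi_T(v_n)=0$. For some $T\in Z_n$ we have $\varphi_T(v_n)=1$.*

*Proof.* Suppose $T\in Z_m$ and $\varphi_T(v_n)\ne0$. By (1), some $n$-element subset $T'\subseteq T$ has $f_n(T')=[n]$. Since $[n]$ is a hole of $Y_n$, the set $T'$ is not a face. Minimality of $T$ gives $T'=T$, so $m=n$.

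For the second statement, apply Lemma 3.1 to the hole $[n]$ and use (1). ∎

Fix $m\geq 2$ and choose $T\in Z_m$ with $\varphi_T(v_m)=1$. For $n\ne m$ and $g\in\mathfrak G$ we have
$$\varphi_T(gv_n)=\varphi_{g^{-1}T}(v_n)=0,$$
because $g^{-1}T\in Z_m$. So $\varphi_T$ vanishes on the submodule generated by $\{v_n:n\ne m\}$, but not on $v_m$. This proves Theorem A(1). ∎

## 4. Proof of Theorem A(2)

We use two known theorems. A surjection $q:L\to E$ from a finite linear order induces a linear order $<_q$ on $E$, by comparing least preimages.

**(GR)** *Let $E_1,\dots,E_s$ be nonempty finite sets, let $L_1,\dots,L_s$ be nonempty finite linear orders, and let $r\ge1$. There are $N_1,\dots,N_s$ with the following property. For every $r$-colouring of the tuples of surjections $([N_i]\to E_i)_i$, there are surjections $p_i:[N_i]\to L_i$ such that, for surjections $q_i:L_i\to E_i$, the colour of $(q_ip_i)_i$ depends only on $(<_{q_i})_i$.*

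This is the standard product form of the Graham–Rothschild theorem for rigid surjections [GR], applied once for each tuple of orders on the $E_i$.

**(Z)** *Let $H\le\operatorname{Sym}(M)$ be closed, with $M$ countable. Suppose that for each finite tuple $\bar a$ there is $t$ with the following property: for every finite $F\subseteq M$ and every finite colouring of $H\bar a$, there is $g\in H$ such that the tuples of $H\bar a$ with entries in $gF$ receive at most $t$ colours. Then $H$ has a closed extremely amenable subgroup with finitely many orbits on each $H$-orbit of tuples.*

This is Zucker's theorem that finite Ramsey degrees yield a precompact Ramsey expansion [Z], combined with [KPT].

**Proposition 4.1.** *For each nonempty marked complex $A$ there is $t$ with the following property. For every nonempty marked complex $B$ and every finite colouring of $\mathfrak B(A)$, there is a cover $h:\Omega\to B$ such that the maps $qh$, for covers $q:B\to A$, receive at most $t$ colours.*

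*Proof.* We may assume that $B$ covers $A$. Let $\mathcal P$ consist of the complexes $D_j$ and $K_j$ with $j\le|V_B|$, and write $X(P)=\operatorname{Hom}(P,X)$ for $P\in\mathcal P$.

By (L1), a vertex map $P\to X$ is a morphism exactly in the following two cases:

- its image is a face;
- $P=K_j$, the map is injective, and its image is a hole.

By (L2), a cover $q:B\to A$ therefore induces surjections $q_P:B(P)\to A(P)$.

Fix a linear order on $V_B$. Fix also a linear order on the cells of $B$ in which cells with fewer vertices come first. Order each $B(P)$ first by image and then lexicographically.

*Claim. As $q$ ranges over the covers $B\to A$, the number of tuples $(<_{q_P})_{P\in\mathcal P}$ is bounded by a number $t$ depending only on $A$.*

The complexes $P$ with at most $|V_A|$ vertices contribute a number of possibilities bounded in terms of $A$.

Suppose $P$ has more than $|V_A|$ vertices, and let $\alpha\in A(P)$. By (L1), its image $S$ is a face. Let $T_S$ be the first face of $B$ with $q(T_S)=S$. By (L2) and the choice of order, $q$ maps $T_S$ bijectively onto $S$.

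The least lift of $\alpha$ is $(q|_{T_S})^{-1}\alpha$. To see this, take any lift, with image $T$. If $|T|>|S|$, then $T$ comes after $T_S$. If $|T|=|S|$, then the lift is not injective, so $T$ is a face and $T\ge T_S$. Finally, there is only one lift with image $T_S$.

Hence the orders $<_{q_P}$, for all these $P$ at once, are determined by two pieces of data: the order on $\Delta_A$ pulled back along $S\mapsto T_S$, and the order on each face $S$ transported from $T_S$. The number of possibilities is bounded in terms of $A$. This proves the claim.

Apply (GR) to the sets $A(P)$ and the orders $B(P)$, with the given number of colours. Let $C$ be the disjoint union of $N_P$ copies of each $P\in\mathcal P$. A morphism $C\to X$ is a tuple of maps $[N_P]\to X(P)$. For $X=A$ or $X=B$, it is a cover whenever all these maps are surjective.

Fix a cover $e:\Omega\to C$. A tuple of surjections $([N_P]\to A(P))_P$ defines a cover $u:C\to A$, and we give the tuple the colour of $ue$. Then (GR) provides a cover $p:C\to B$ such that the colour of $qpe$ depends only on $(<_{q_P})_P$. Take $h=pe$. ∎

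We now verify the hypothesis of (Z) for $\mathfrak G$ acting on $\mathbb B$. The orbit of a tuple $\bar a$ is a set $\mathfrak B(A)$. An enumeration of a finite set $F\subseteq\mathbb B$ is a cover $h_0:\Omega\to B$.

Given a colouring, take $h$ from Proposition 4.1 and write $h=h_0g^{-1}$ with $g\in\mathfrak G$. A tuple with entries in $gF$ has the form $qh$ for some vertex map $q$. If this tuple lies in $\mathfrak B(A)$, then $q$ is a cover $B\to A$, since $\operatorname{im}(qh)=\operatorname{im}q$. So these tuples receive at most $t$ colours.

By (Z) and Corollary 2.3, $\mathfrak G$ has a closed, oligomorphic, extremely amenable subgroup. The closure of its image in $\operatorname{Sym}(W)$ is a subgroup of $G$ with the same three properties. This completes the proof of Theorem A. ∎

## 5. Proof of Theorem B

### 5.1 The groups

Fix a connected locally finite simple graph $\Gamma$ with at least two vertices. A *$\Gamma$-structure* consists of:

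- a linearly ordered set $Q$ of *heights*;
- disjoint sets $X_v$ of *points*, one for each vertex $v$, and a height function $h:\bigcup_vX_v\to Q$;
- for each $x\in X_v$, each neighbour $w$ of $v$ and each $q<h(x)$, a point $f_w(x,q)\in X_w$ of height $q$.

No identities are imposed. A structure is *finite* if it has finitely many elements in total, and the empty structure is allowed. A subset is *closed* if it is closed under $h$ and the $f_w$. We write $\langle S\rangle$ for the closure of $S$. To fit the usual form of Fraïssé's theorem, name the sorts by unary predicates and let each operation return its first argument where it is undefined.

The closure of $n$ elements has at most $n$ heights. Each $f_w$ strictly lowers height, so every point of the closure is obtained from a generator by fewer than $n$ applications of these operations. As $\Gamma$ is locally finite, we obtain:

**(Fin)** Up to isomorphism, there are finitely many structures with a generating $n$-tuple of prescribed sorts, and all of them are finite.

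Let $B_1,B_2$ be finite structures meeting in a common closed substructure $A$. Choose a linear order on the union of their heights that extends both orders. Define the *free amalgam* $B_1*_AB_2$ by starting from $B_1\cup B_2$ and treating the heights from top to bottom. At height $q$, add a separate new point for each required value $f_w(x,q)$ that is not yet defined, where $x$ may be old or new. The result is finite, and $B_1$ and $B_2$ are closed in it.

**(Free)** Suppose $B_i'\subseteq B_i$ are closed and $B_1'\cap A=B_2'\cap A=A'$. Then the closure of $B_1'\cup B_2'$ in $B_1*_AB_2$ is $B_1'*_{A'}B_2'$, for the induced order.

Indeed, $(B_1'\cup B_2')\cap B_i=B_i'$. So a value missing from $B_1'\cup B_2'$ is also missing from $B_1\cup B_2$, and it receives its own new point. The same holds for every value at a new point.

The finite $\Gamma$-structures thus have a Fraïssé limit $M=M_\Gamma$. Every isomorphism between finite closed subsets of $M$ extends to an automorphism. Every finite extension of a finite closed subset embeds in $M$ over that subset.

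In the rest of this section, $G=G_\Gamma=\operatorname{Aut}(M)$. We write $G_{(A)}$ and $G_{\{A\}}$ for the pointwise and setwise stabilizers of $A$.

**Lemma 5.1.**

1. *The orbits of $G$ on $M$ are $Q$ and the sets $X_v$.*
2. *If $A$ is finite and closed, every element outside $A$ has infinite $G_{(A)}$-orbit.*
3. *For each vertex $o$, restriction to $X_o$ is a topological isomorphism of $G$ onto a closed oligomorphic subgroup of $\operatorname{Sym}(X_o)$.*

*Proof.* (1) We have $\langle q\rangle=\{q\}$ and $\langle x\rangle=\{x,h(x)\}$, so this follows from homogeneity.

(2) For $a\notin A$, repeated free amalgamation gives arbitrarily many copies of $\langle A\cup\{a\}\rangle$ over $A$ that pairwise meet in $A$.

(3) The action is oligomorphic by (Fin) and homogeneity. By (1), the map $h:X_v\to Q$ is surjective. Likewise, for adjacent $v,w$, every point of $X_w$ has the form $f_w(x,q)$ with $x\in X_v$. Since $\Gamma$ is connected, every element of $M$ lies in the closure of a finite subset of $X_o$. So restriction is an embedding of topological groups. Its image is Polish, hence closed. ∎

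### 5.2 Open subgroups

The next proposition is the analogue of Snowden's classification of transitive sets [S, §4.3].

**Proposition 5.2.** *For every open subgroup $H\le G$ there is a finite closed set $A$ with $G_{(A)}\le H\le G_{\{A\}}$.*

*Proof.* Choose a finite closed set $A$ of least size with $G_{(A)}\le H$. Suppose that $kA\ne A$ for some $k\in H$. Then $G_{(kA)}\le H$. Put $D=\langle A\cup kA\rangle$.

Every embedding $A\to M$ has the form $g|_A$ with $g\in G$. Declare $g|_A\sim g'|_A$ if $gH=g'H$. This is a well-defined $G$-invariant equivalence relation. The inclusion $\iota$ is equivalent to $g|_A$ exactly when $g\in H$.

We will find a closed set $A_0\subsetneq A$ such that all embeddings of $A$ fixing $A_0$ pointwise are equivalent. This gives $G_{(A_0)}\le H$, contradicting minimality.

*Case 1: some height $q$ of $A$ is not in $kA$.* Delete $q$ and all points of height $q$ from $A$ and from $D$. The resulting sets $A_0$ and $D_0$ are closed, and $kA\subseteq D_0$. Hence $G_{(D_0)}\le H$.

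Call a pair $(e,e')$ of embeddings of $A$ over $A_0$ *free* if $e'(q)<e(q)$ and $\langle eA\cup e'A\rangle$ is the free amalgam of $eA$ and $e'A$ over $A_0$. These conditions determine the order on all the heights involved. By homogeneity, the free pairs form a single $G_{(A_0)}$-orbit.

Freely amalgamate $D$ with a copy of itself over $D_0$, placing the copy of $q$ immediately below $q$. Embed the result in $M$ over $D$. The isomorphism from $D$ to its copy extends to some $g\in G_{(D_0)}\le H$. By (Free), the pair $(\iota,g|_A)$ is free. Its members are equivalent, so the members of every free pair are equivalent.

Now let $e_1,e_2$ be any embeddings of $A$ over $A_0$. Freely amalgamate $\langle e_1A\cup e_2A\rangle$ with a copy of $A$ over $A_0$, placing the copy of $q$ immediately below $\min(e_1(q),e_2(q))$. Embedding the result in $M$ over $\langle e_1A\cup e_2A\rangle$ gives a third embedding $e_3$. By (Free), both $(e_1,e_3)$ and $(e_2,e_3)$ are free. Thus $e_1\sim e_3\sim e_2$.

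*Case 2: every height of $A$ is in $kA$.* Then $A$ and $kA$ have the same heights, so $D=A\cup kA$. Choose a point $x\in A\setminus kA$ of greatest height.

Every point of $D$ higher than $x$ lies in the closed set $kA$, as does every height of $D$. So $x$ is not a value of any $f_w$ on $D$. Hence $A_0=A\setminus\{x\}$ and $D_0=D\setminus\{x\}$ are closed, and $kA\subseteq D_0$. By Lemma 5.1(2), some $g\in G_{(D_0)}\le H$ moves $x$.

For distinct embeddings $e,e'$ of $A$ over $A_0$, the set $A_0\cup\{e(x),e'(x)\}$ is closed, and its structure is determined by that of $A$. So all such pairs $(e,e')$ are conjugate under $G_{(A_0)}$. One of them is the equivalent pair $(\iota,g|_A)$. Thus all embeddings of $A$ over $A_0$ are equivalent. ∎

Call an open subgroup $H$ *connected* if it has no proper open subgroup of finite index. In Snowden's terminology, this says that $G/H$ is simply connected.

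**Corollary 5.3.** *The map $A\mapsto G_{(A)}$ is an anti-isomorphism from the poset of finite closed sets to the poset of connected open subgroups. The group $G$ is G-finite.*

*Proof.* By Proposition 5.2, every open subgroup contains some $G_{(A)}$ with finite index. So every connected open subgroup has this form.

Conversely, let $H$ be open of finite index in $G_{(A)}$. Choose a finite closed set $B$ with $G_{(B)}$ of finite index in $H$. The elements of $B$ have finite $G_{(A)}$-orbits, so $B\subseteq A$ by Lemma 5.1(2). Hence $H=G_{(A)}$, and $G_{(A)}$ is connected.

The same lemma shows that $A$ is the fixed set of $G_{(A)}$, which gives the anti-isomorphism. Finally, a connected open subgroup of finite index in an open subgroup is its least open subgroup of finite index. ∎

### 5.3 Recovering the graph

Let $\theta:G_\Gamma\to G_{\Gamma'}$ be a topological isomorphism. By Corollary 5.3, it induces a $\theta$-equivariant isomorphism between the lattices of finite closed sets.

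The nonempty join-irreducible members of these lattices are exactly the sets $\langle q\rangle=\{q\}$ and $\langle x\rangle=\{x,h(x)\}$. Distinct elements have distinct closures. We therefore obtain a bijection
$$\pi:M_\Gamma\to M_{\Gamma'},\qquad \theta(g)=\pi g\pi^{-1},$$
that preserves closures of finite sets.

The bijection $\pi$ maps heights to heights and commutes with $h$. It maps orbits to orbits, so $\pi(X_v)=X_{\sigma(v)}$ for a bijection $\sigma$ between the vertex sets.

For $x\in X_v$ and $q\in Q$,
$$
\langle x,q\rangle=\begin{cases}\{x,h(x),q\}&\text{if }q\ge h(x),\\ \{x,h(x),q\}\cup\{f_w(x,q):w\text{ adjacent to }v\}&\text{if }q<h(x).\end{cases}\tag{2}
$$
Thus a vertex $w\neq v$ is adjacent to $v$ exactly when one of these closures meets $X_w$. So $\sigma$ is a graph isomorphism.

Every vertex has a neighbour, so the two cases of (2) are distinguished by the size of the closure. It follows that $\pi$ preserves the order on heights. Formula (2) also gives
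$$\pi f_w(x,q)=f_{\sigma(w)}(\pi x,\pi q).$$

Conversely, by uniqueness of Fraïssé limits, any graph isomorphism $\sigma:\Gamma\to\Gamma'$ is induced by such a bijection $\pi$. Conjugation by $\pi$ is then a topological isomorphism $G_\Gamma\to G_{\Gamma'}$. This proves Theorem B(1).

For $\Gamma'=\Gamma$, we have constructed a surjective homomorphism $\theta\mapsto\sigma$ from $\operatorname{Aut}(G_\Gamma)$ to $\operatorname{Aut}(\Gamma)$. If $\sigma$ is the identity, then $\pi\in G_\Gamma$, so $\theta$ is inner. Inner automorphisms clearly give $\sigma=\mathrm{id}$. This proves Theorem B(2).

For the two-way infinite path, $\operatorname{Out}(G_\Gamma)$ is the infinite dihedral group. It is countably infinite, so it is not profinite.

### 5.4 Borel complexity

Let $\Gamma$ have vertex set $\mathbb N$. Whether a finite code describes a $\Gamma$-structure, or an embedding between two of them, is a Borel condition on $\Gamma$. Run the Fraïssé construction with fixed bookkeeping, always choosing the least suitable code. This produces a copy of $M_\Gamma$ on $\mathbb N$ that depends on $\Gamma$ in a Borel way. Enumerate the sort $X_0$ in increasing order, and use Lemma 5.1(3) to regard $G_\Gamma$ as a closed subgroup of $\operatorname{Sym}(\mathbb N)$.

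The standard Borel structure on closed subgroups is generated by the conditions "some element maps $\bar a$ to $\bar b$". For $G_\Gamma$, this condition holds exactly when $\bar a\mapsto\bar b$ extends to an isomorphism of the finite closures. That is a Borel condition on $\Gamma$, which proves Theorem B(3).

It is known that $E_\infty$ reduces to isomorphism of connected locally finite graphs [JKL]. We recall a reduction. By [DJK], we may take $E_\infty$ to be the orbit relation of left translation on subsets $S$ of the free group $F_2=\langle a,b\rangle$.

In the Cayley graph, replace each edge from $g$ to $ga$ by a path of length 3, and each edge from $g$ to $gb$ by a path of length 4. Attach a leaf to the first interior vertex of each path, and a leaf to each $g\in S$. Call the result $\Gamma_S$.

The group elements are the vertices of degree at least 4, and the elements of $S$ are those of degree 5. The paths record the labels and directions of the Cayley edges. Hence $\Gamma_S\cong\Gamma_{S'}$ exactly when $S'$ is a left translate of $S$.

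Thus $S\mapsto G_{\Gamma_S}$ is a Borel reduction of $E_\infty$ to topological isomorphism of closed oligomorphic groups. The reverse reduction is the theorem of [NST] quoted in §1.2. This completes the proof of Theorem B. ∎

## References

- **[B]** G. Barmpalias et al., *Open problems in computability theory and descriptive set theory*, arXiv:2507.03972.
- **[BFKM]** M. Bojańczyk, J. Fijalkow, B. Klin, J. Moerman, *Orbit-finite-dimensional vector spaces and weighted register automata*, TheoretiCS 3 (2024).
- **[CE]** A. R. Camina, D. M. Evans, *Some infinite permutation modules*, Quart. J. Math. 42 (1991), 15–26.
- **[DJK]** R. Dougherty, S. Jackson, A. S. Kechris, *The structure of hyperfinite Borel equivalence relations*, Trans. Amer. Math. Soc. 341 (1994).
- **[E]** D. M. Evans, *Permutation modules for Ramsey structures*, arXiv:2603.29606.
- **[GR]** R. L. Graham, B. L. Rothschild, *Ramsey's theorem for n-parameter sets*, Trans. Amer. Math. Soc. 159 (1971).
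- **[IS]** T. Irwin, S. Solecki, *Projective Fraïssé limits and the pseudo-arc*, Trans. Amer. Math. Soc. 358 (2006).
- **[JKL]** S. Jackson, A. S. Kechris, A. Louveau, *Countable Borel equivalence relations*, J. Math. Log. 2 (2002).
- **[KNT]** A. S. Kechris, A. Nies, K. Tent, *The complexity of topological group isomorphism*, J. Symb. Log. 83 (2018).
- **[KPT]** A. S. Kechris, V. G. Pestov, S. Todorčević, *Fraïssé limits, Ramsey theory, and topological dynamics of automorphism groups*, Geom. Funct. Anal. 15 (2005).
- **[NP]** A. Nies, G. Paolini, *Oligomorphic groups, their automorphism groups, and the complexity of their isomorphism*, arXiv:2410.02248.
- **[NST]** A. Nies, P. Schlicht, K. Tent, *Coarse groups, and the isomorphism problem for oligomorphic groups*, J. Math. Log. 22 (2022).
- **[P]** G. Paolini, *The isomorphism problem for oligomorphic groups with weak elimination of imaginaries*, arXiv:2404.04529.
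- **[S]** A. Snowden, *Regular categories, oligomorphic monoids, and tensor categories*, arXiv preprint, March 2024.
- **[YBK]** J. Yang, M. Bojańczyk, B. Klin, *The finite length property of the Rado graph and friends*, LICS 2026; arXiv:2605.21681.
- **[Z]** A. Zucker, *Topological dynamics of automorphism groups, ultrafilter combinatorics, and the Generic Point Problem*, Trans. Amer. Math. Soc. 368 (2016).
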